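\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\HH}{{\bf H}^3}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ax}{\operatorname{ax}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{$\Box$\medskip}

\begin{document}

\title{The value of the Margulis constant\\ for Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Margulis constant for Kleinian groups is $c=.15584\ldots$. Thus the elements of a discrete M\"obius group which move a given point of $\HH$ less than $c$ generate an elementary group, and no larger constant has this property. The only extremal group is the lattice of least covolume. We also show that the sharp bound $.1829\ldots$ of Gehring and Martin holds for all nonelementary discrete two-generator groups, with no restriction on the generators.
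\end{abstract}

\section{Introduction}

We identify the M\"obius group ${\bf M}={\rm PSL}(2,{\bf C})$ with the group of orientation preserving isometries of $\HH$, and write $h$ for the hyperbolic metric. For $f,g\in{\bf M}$ put
\[ \beta(f)=\tr^2(f)-4,\qquad \gamma(f,g)=\tr(fgf^{-1}g^{-1})-2 .\]
If $\gamma(f,g)\ne0$, the parameters $(\gamma(f,g),\beta(f),\beta(g))$ determine the conjugacy class of $\langle f,g\rangle$. A discrete group is {\em elementary} if it fixes a point of $\HH\cup\partial\HH$ or preserves a line.

The {\em Margulis constant} $c_K$ is the largest number such that, whenever $G\subset{\bf M}$ is discrete and $x\in\HH$, the elements $f\in G$ with $h(x,f(x))<c_K$ generate an elementary group. Yamada \cite{Y} found the corresponding constant for Fuchsian groups, $c_F=.2629\ldots$. Gehring and Martin began the determination of $c_K$ with the following result \cite[Theorem 1.7]{GM1}.

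\begin{theorem}\label{GM}
Let $\langle f,g\rangle$ be discrete and nonelementary, with $f$ parabolic or elliptic of order at least $3$. Then for all $x\in\HH$,
\begin{equation}\label{two}
\max\{h(x,f(x)),h(x,g(x))\}\ge
{\rm arccosh}\,\frac{2\sqrt{8+2\sqrt5}-1-\sqrt5}{6-\sqrt5}=.1829\ldots.
\end{equation}
The bound is attained, and only by elliptics of orders $3$ and $2$.
\end{theorem}

We complete the determination here. Define
\[ \omega_0=1.5+.6066\ldots i,\qquad \omega_1=2.7881\ldots+.4013\ldots i \]
by requiring that $-\omega_0$ and $\omega_1-3$ be roots of the irreducible polynomials
\begin{equation}\label{polys}
z^4+6z^3+12z^2+9z+1\quad\mbox{and}\quad z^4+5z^3+7z^2+3z+1 ,
\end{equation}
respectively. The group $\Gamma_0$ with parameters $(-\omega_0,-3,-4)$ is the lattice of least covolume in ${\bf M}$ \cite{GM3}, \cite{MM}.

\begin{theorem}\label{main}
Let $u$ be the positive root of
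\begin{equation}\label{u}
9u^2+6\Bigl(4+\sqrt{4+\sqrt5}\Bigr)u=\sqrt5-2
\end{equation}
and let $c=2\,{\rm arctanh}\sqrt u=.15584\ldots$. Then $c_K=c$. If the elements of a discrete group $G$ which move some point at most $c$ generate a nonelementary group, then $G$ is conjugate to $\Gamma_0$.
\end{theorem}

Martin's survey \cite[\S3]{Ma} records sharp bounds for several special configurations, and a reduction, credited to Inada, to groups generated by three elements of order $2$. It also states that one such group has Margulis constant $.1324\ldots$ and conjectures that this number is $c_K$. Theorem \ref{main} disproves the conjecture, and it is incompatible with the value stated for that example. We have not examined the computation behind that value, and we use none of these statements.

We can also remove the hypothesis on $f$ from Theorem \ref{GM}.

\begin{theorem}\label{twogen}
Inequality \eqref{two} holds, with the same cases of equality, for every discrete nonelementary group $\langle f,g\rangle$. If $f$ is loxodromic, its left side exceeds $\frac12\log\frac32=.2027\ldots$.
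\end{theorem}

Both theorems come from a result on the triple
\[ t(f,g)=(t_1,t_2,t_3)=\bigl(\beta(f)+4,\,-\gamma(f,g),\,\gamma(f,g)-\beta(f)\bigr). \]
Its entries have sum $4$, so $\|t\|=|t_1|+|t_2|+|t_3|\ge4$, with equality exactly when they are nonnegative. Call $t$ {\em admissible} if $t_1t_2t_3\ne0$ and $t=t(f,g)$ for a discrete group $\langle f,g\rangle$. Call it {\em exceptional} if, up to order and complex conjugation, it is $(1,\omega_0,3-\omega_0)$ or $(1,\omega_1,3-\omega_1)$.

\begin{theorem}\label{gap}
An admissible triple with $4<\|t\|\le13/3$ is exceptional.
\end{theorem}

We say that $t$ is {\em loxodromic} if no entry lies in $[0,4]$. Theorem \ref{gap} is proved in \S3 and \S4, which treat the cases where

1. $t$ is not loxodromic,

2. $t$ is loxodromic.

\noindent The first case follows from known results on elliptic axes. In the second we take a counterexample with $\|t\|$ least and apply trace polynomials to it. These polynomials and the device of adjoining half-turns come from the work of J\o rgensen and of Gehring and Martin \cite{GM2}, and the symmetry among the entries of $t$ is implicit in \cite[Lemma 4.3]{GM1}. Theorems \ref{twogen} and \ref{main} are proved in \S5 and \S6. Apart from the quoted results, every numerical step can be checked on a hand calculator.

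\section{Preliminary results}

We write $\fix(f)$ for the fixed set of $f$ in $\partial\HH$. For nonparabolic $f,g\ne id$, let $\ax(f)$ be the axis of $f$, $\tau(f)$ its translation length and $\delta(f,g)$ the distance between the axes. From \cite[\S2, \S4]{GM1} we have
\begin{align}
4\cosh\tau(f)&=|\beta(f)+4|+|\beta(f)|,\label{tau}\\
4\cosh h(x,f(x))&=|\beta(f)+4|+|\beta(f)|\cosh 2h(x,\ax(f)),\label{disp}\\
|\beta(f)\beta(g)|\cosh2\delta(f,g)&=|4\gamma(f,g)+\beta(f)\beta(g)|+|4\gamma(f,g)|,\label{dist}
\end{align}
and, for all $f,g$ and $t=t(f,g)$,
\begin{equation}\label{conj}
\gamma(f,gfg^{-1})=-t_2t_3 .
\end{equation}
By \eqref{dist}, \eqref{conj} and the parallelogram law,
\begin{equation}\label{norm}
\|t(f,g)\|=|\beta(f)+4|+|\beta(f)|\cosh\delta(f,gfg^{-1})
\end{equation}
for nonparabolic $f\ne id$. Put $\kappa=.198$. We quote five results. In the first four, $\langle f,g\rangle$ is discrete.

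\begin{itemize}
\item[(A)] If $\beta(f)=\beta(g)\ne-4$ and $\gamma(f,g)\neq0$, then $|\gamma(f,g)|\ge2-2\cos(\pi/7)>\kappa$ (Cao \cite{C}).
\item[(B)] If $f$ is parabolic and $\gamma(f,g)\ne0$, then $|\gamma(f,g)|\ge1$. If $f$ is loxodromic and $\gamma(f,g)=0$, then $g$ fixes both points of $\fix(f)$ \cite[Chapter 5]{B}.
\item[(C)] If $f,g$ are elliptic of order $n\ge3$ and $\delta(f,g)>0$, then $\delta(f,g)\ge b(n)$, where $\sin^2(\pi/n)\cosh b(n)$ equals
\[ \tfrac{1+\sqrt5}4,\quad\tfrac{1+\sqrt3}4,\quad\tfrac12,\quad\tfrac12,\quad\cos^2(\pi/n)-\tfrac12 \]
for $n=3,4,5,6$ and $n\ge7$ \cite[Theorem 4.18]{GM2}. In particular $b(3)>.394$, $b(4)>.831$ and $b(5)>.913$.
\item[(D)] If $f,g$ have orders $3,2$ and $0<\delta(f,g)\le.2336$, then $\gamma(f,g)$ or $-3-\gamma(f,g)$ is a nonreal root of one of the polynomials \eqref{polys}. This is the beginning of the spectrum $.1970\ldots$, $.2108\ldots$, $.2337\ldots$ of axial distances, obtained by disk covering; see \cite{GMM}, \cite[\S2, \S6]{GMMR} and \cite{GM3}.
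\item[(E)] An algebraic limit of nonelementary discrete groups with a fixed finite number of generators is nonelementary and discrete \cite{JK}.
\end{itemize}

Give ${\bf C}^3$ the standard bilinear product. If $v\cdot v=1$, let $r_v$ be the half-turn with matrix $i(v_1\sigma_1+v_2\sigma_2+v_3\sigma_3)$, where the $\sigma_j$ are the Pauli matrices. Every half-turn has this form, and ${\bf M}$ acts on the vectors $v$ as ${\rm SO}(3,{\bf C})$. With $o=(0,0,1)\in\HH$,
\begin{gather*}
\tr^2(r_vr_w)=4(v\cdot w)^2,\qquad \tr^2(r_vr_wr_z)=4\det(v,w,z)^2,\\
\sinh h(o,\ax(r_v))=|\im v| .
\end{gather*}
Let $r_1,r_2,r_3=r_1r_2$ be the half-turns given by the standard basis. For a triple $t$ with sum $4$, choose $z$ with $4z_j^2=t_j$ and put $G(t)=\langle r_1,r_2,r_z\rangle$. The conjugacy class of $G(t)$ depends neither on the signs of the $z_j$ nor on their order.

\begin{lemma}\label{sym}
A triple with sum $4$ and nonzero entries is admissible if and only if $G(t)$ is discrete. Hence admissibility is preserved by permutations and by complex conjugation.
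\end{lemma}
\pf Let $F=r_1r_z$. The Fricke identity gives $t(F,r_2)=t$, which proves sufficiency. Conjugation by $r_1$ inverts the generators of $H=\langle F,r_2Fr_2\rangle$ and conjugation by $r_2$ exchanges them, so $H$ has index at most $4$ in $G(t)$. If $t=t(f,g)$, then $H$ is conjugate to $\langle f,gfg^{-1}\rangle$ by \eqref{conj}. This proves necessity. \eop

The next lemma therefore holds with the entries in any order.

\begin{lemma}\label{ineq}
If $t$ is admissible, then
\begin{gather}
|t_2t_3|\ge\kappa,\qquad |t_1|^2|t_2t_3|\ge\kappa,\label{I1}\\
|t_1-2|^2|t_1t_3|\ge\kappa\quad\mbox{if }t_1\ne2,\label{I2}\\
|t_1-1|^4|t_2t_3|\ge\kappa\quad\mbox{if }t_1\ne1.\label{I3}
\end{gather}
If $t$ is also loxodromic, then $(t_1,w,t_2+t_3-w)$ is admissible for $w=t_2t_3$ and for $w=(t_2-1)^2t_3$, and
\begin{equation}\label{I4}
|(t_2-1)(t_3-1)|^4\,|t_1t_2t_3|\ge\kappa .
\end{equation}
\end{lemma}
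\pf The first inequality is (A) together with \eqref{conj}. Take $f=r_1r_z$ and $g=r_2r_z$ in $G(t)$, so that $\tr^2f=t_1$, $\tr^2g=t_2$ and $\gamma(f,g)=-t_3$. Replacing $f$ by $f^2$ or $f^3$ multiplies $\gamma(f,g)$ by $\tr^2f$ or $(\tr^2f-1)^2$, and similarly for $g$. Thus
\begin{align*}
t(f^2,g)&=\bigl((t_1-2)^2,\ t_1t_3,\ t_1t_2\bigr),\\
t(f^3,g)&=\bigl(t_1(t_1-3)^2,\ (t_1-1)^2t_3,\ (t_1-1)^2t_2\bigr).
\end{align*}
The first inequality for these triples gives the rest of \eqref{I1}--\eqref{I3}. The cases $t_1=2$ of \eqref{I1} and $t_1=3$ of \eqref{I3} follow from the first inequality for $t$.

The two triples in the statement are $t(f,g^n)$, $n=2,3$. If the third entry vanished, $g^n$ would preserve $\fix(f)$ by \eqref{conj} and (B). Being loxodromic, it would fix both points, and then $w=0$, which is false. Finally \eqref{I4} is \eqref{I3} for the entry $t_2+t_3-t_2t_3=1-(t_2-1)(t_3-1)$. \eop

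Two estimates connect $\|t\|$ with displacements.

\begin{lemma}\label{sum}
For $f,g\in{\bf M}$ and $x\in\HH$,
\[ \|t(f,g)\|\le4\cosh\bigl(h(x,f(x))+h(x,g(x))\bigr).\]
\end{lemma}
\pf By continuity we may suppose $\beta(f)\ne0$. Both $f$ and $gfg^{-1}$ move the midpoint of $[x,g(x)]$ at most $h(x,f(x))+h(x,g(x))$. One of their axes is at distance at least $\delta(f,gfg^{-1})/2$ from it. Apply \eqref{disp} and \eqref{norm}. \eop

From now on $s=.078$. Note that $\sinh(c/2)=.0779998\ldots<s$.

\begin{lemma}\label{three}
If the axes of three half-turns $a_1,a_2,a_3$ pass within $r={\rm arcsinh}\,s$ of a point $x$, then $\|t(a_1a_2,a_3)\|\le4.3332<13/3$.
\end{lemma}
\pf By continuity we may suppose that the first two axes have a common perpendicular $\ell=\ax(a_1a_2)$. Let $d$ be the distance and $\alpha\in[0,\pi/2]$ the angle between them. Put
\[ n=\sinh^2(d/2),\qquad m=\sin^2(\alpha/2),\qquad R=h(x,\ell).\]
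Then $\tau(a_1a_2)=2d$ and $|\beta(a_1a_2)|=4(\sin^2\alpha+\sinh^2d)=16(m+n)(1+n-m)$. The distance from $\ell$ to $a_3(\ell)$ is at most $2(R+r)$. So by \eqref{tau} and \eqref{norm},
\[ \|t\|-4\le32\bigl[n(1+n)+(1+n-m)(m+n)\sinh^2(R+r)\bigr].\]
Suppose that a line perpendicular to $\ell$ differs from $x$ by $\eta$ in height along $\ell$ and by $\vartheta$ in angle about $\ell$. Then $\sinh^2$ of its distance from $x$ is $\cosh^2R\sinh^2\eta+\sinh^2R\sin^2\vartheta$. Averaging over the first two axes gives $s^2\ge n+(m+n)\sinh^2R$.

Write $n=s^2(1-w^2)$ and $m+s^2=(1+s^2)v^2$ with $v,w\ge0$. Then $w\le1$, $v^2<.51$ and
\[ \sqrt{m+n}\,\sinh(R+r)\le\sqrt{(s^2-n)(1+s^2)}+s\sqrt{m+s^2}=s\sqrt{1+s^2}\,(v+w).\]
Since $n\le s^2$, it follows that
\[ \|t\|-4\le32s^2(1+s^2)\bigl[(1+s^2)A+s^2B\bigr],\]
where
\begin{align*}
A&=1-w^2+(1-v^2)(v+w)^2=2-v^2-(vw-1+v^2)^2,\\
B&=(1-w^2)\bigl((v+w)^2-1\bigr)=v^2-(vw-1+w^2)^2<.51 .
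\end{align*}
If $v\ge3/5$, then $A\le1.64$. Otherwise $A$ increases with $w$, and $A\le(1-v)(1+v)^3\le27/16$. Substitution gives $\|t\|-4\le.3332$. \eop

\section{Case where $t$ is not loxodromic}

\begin{theorem}\label{ell}
If $t$ is admissible and not loxodromic, and if $4<\|t\|\le13/3$, then $t$ is exceptional.
\end{theorem}
\pf We may assume that $0<t_1\le4$. Take $f=r_1r_z$ and $g=r_2$ in $G(t)$. If $t_1=4$, then $\|t\|=4+2|t_2|\ge6$ by (B). Hence $f$ is elliptic of order $n\ge3$, and $\delta(f,gfg^{-1})>0$ by \eqref{norm}. For $n\ge4$, (C) gives
\[ \|t\|-4\ge4\sin^2(\pi/n)(\cosh b(n)-1)>.49 .\]
So $n=3$ and $t_1=1$. By \eqref{dist}, $3<3\cosh2\delta(f,g)=|t_2|+|t_3|\le10/3$. Thus $0<\delta(f,g)<.2336$, and (D) applies. \eop

\section{Case where $t$ is loxodromic}

The following result completes the proof of Theorem \ref{gap}.

\begin{theorem}\label{lox}
If $t$ is admissible and loxodromic, then $\|t\|>13/3$.
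\end{theorem}

Suppose that there are counterexamples. They form a compact set. Indeed, by \eqref{I1} and \eqref{I3}, a limit $t$ of counterexamples has no entry $0$ or $1$. By (E), $G(t)$ is discrete and nonelementary, so $t$ is admissible. Also $\|t\|>4$, since otherwise $G(t)$ fixes $o$. Theorem \ref{ell} now shows that $t$ is loxodromic.

Fix a counterexample with $\|t\|$ least, and write
\[ t_j=x_j+iy_j,\qquad p_j=|t_j|,\qquad e_j=p_j-x_j .\]
For real $a$ we have $|t_j-a|^2=(p_j-a)^2+2ae_j$. Since $|4-t_j|\le13/3-p_j$,
\begin{equation}\label{e}
e_1+e_2+e_3\le\tfrac13,\qquad e_j\le(25-6p_j)/72 .
\end{equation}
By Lemma \ref{sym} we may arrange that $p_3\le p_1,p_2$, that $y_3\ge0$ and that $y_1\le y_2$. Put $p=p_3$ and $q=p_1$. As $p_1p_2\le(13/3-p)^2/4$, \eqref{I1} gives $p(13/3-p)\ge2\sqrt\kappa$. Hence
\[ .216<p\le13/9 .\]
In particular $t_3$ is not negative, since $e_3\le1/3$. So $y_3>0>y_1$, and we can write
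\[ t_3=pe^{2i\phi},\qquad t_1=qe^{-2i\psi},\qquad 0<\phi,\psi<\pi/2,\qquad k=\frac{\tan\psi}{\tan\phi}.\]
We shall show that minimality forces $k<1/5$, and that this contradicts Lemma \ref{ineq}. Define $\sigma$, $\bar q$, $L_0$ by a column of the following table which contains $p$.
\[
\begin{array}{c|cccccc}
p&[.216,.35]&[.35,.43]&[.43,.52]&[.52,.9]&[.9,1.25]&[1.25,\frac{13}9]\\ \hline
\sigma&.287&.37&.43&.49&.53&.384\\
\bar q&2.831&2.614&2.474&2.324&1.904&1.7\\
L_0&3.055&2.971&2.908&2.848&2.848&2.992
\end{array}
\]

\begin{lemma}\label{mod}
For $j=1,2$ we have $p_j\ge1+\sigma$ and $p_j+\frac65e_j\le\frac{10}3-\sigma-p\le\bar q$.
\end{lemma}
\pf Let $\{j,l\}=\{1,2\}$. By \eqref{I4}, \eqref{e} and the arithmetic--geometric mean inequality,
\begin{equation}\label{am}
\tfrac12\bigl((p_l-1)^2+(1-p)^2\bigr)+\tfrac13-e_j\ge|(t_l-1)(t_3-1)|\ge\Bigl(\frac\kappa{p_1p_2p}\Bigr)^{1/4}.
\end{equation}
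Suppose that $p_l\le1$. Then $m=p_lp\in[\kappa,1]$ and $-m\le2\sqrt m-1\le p_l+p-1\le m$. Thus
\[ (p_l-1)^2+(1-p)^2=(p_l+p-1)^2+1-2m\le(1-m)^2 \]
and $p_j\le13/3-2\sqrt m<3.45$. So $\kappa\le3.45\,m\,(\frac12(1-m)^2+\frac13)^4$. On each of $[\kappa,.3]$, $[.3,.5]$, $[.5,1]$, bounding the two factors at the endpoints shows that the right side is below $.194$. Hence $p_l>1$.

Now \eqref{am} gives $(p_l-1)^2\ge\Phi(p)+2e_j$, where
\[ \Phi(p)=2\Bigl(\frac{4\kappa}{p(13/3-p)^2}\Bigr)^{1/4}-\frac23-(1-p)^2 .\]
On $[.216,.7]$ we have $\Phi'(p)\ge2(1-p)-.32/p>0$. The values of $\Phi$ at $.216$, $.35$, $.43$, $.52$ exceed $.0825$, $.139$, $.187$, $.2407$. On $[.7,13/9]$ we have $\Phi(p)\ge.345-(1-p)^2$, because the first term of $\Phi$ decreases. Therefore $\Phi(p)\ge\sigma^2$, and
\[ p_l-1\ge\sqrt{\sigma^2+2e_j}\ge\sigma+\tfrac65e_j .\]
The lemma follows since $p_j\le13/3-p-p_l$. \eop

In particular \eqref{e} gives
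\begin{equation}\label{psi}
\sin^2\psi=\frac{e_1}{2q}\le\frac{25-6q}{144q}<.094 .
\end{equation}

\begin{lemma}
We have
\begin{gather}
q+pk^2+(p+q)\tan^2\psi\ge(1+k)^2,\label{D}\\
q(1-k)^2+4p\bigl(k^2+(1-k^2)\sin^2\psi\bigr)\ge2(1-k^2).\label{C}
\end{gather}
\end{lemma}
\pf Let $w=t_1t_3$ or $w=(t_1-1)^2t_3$. By Lemma \ref{ineq}, $t'=(t_2,w,t_1+t_3-w)$ is admissible, and $\|t'\|>4$ because $t_2\notin[0,4]$. We claim that $\|t'\|\ge\|t\|$.

If not, then $t'$ is exceptional, by minimality and Theorem \ref{ell}. Lemma \ref{mod} excludes $3-\omega_1$, $\omega_1$ and their conjugates as values of $t_2$; for $\omega_1$ one has $p_2+\frac65e_2>2.85$. So $t_2$ is $\omega_0$ or $\bar\omega_0$, the other entries of $t'$ are $1$ and $\bar t_2$, and $p+q<2.716$. By \eqref{e},
\[ |(t_1-1)^2t_3|\le(2.716-q)\bigl((q-1)^2+(25-6q)/36\bigr)<.98, \]
the maximum for $q\ge1$ being at $q=1.977\ldots$. Hence $w=t_1t_3$. Since $t_1+t_3-t_1t_3\ne1$, we get $t_1t_3=1$. Then $(t_3-1)^2=t_3(2-t_2)$, and $p<1/2$ because $p+1/p\ge|4-t_2|>5/2$. The left side of \eqref{I4} becomes $.3819\ldots p^2<\kappa$. This proves the claim.

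Thus $|t_1+t_3-w|\ge p+q-|w|$. For the two choices of $w$ the right side is
\[ 1-(p-1)(q-1)\quad\mbox{and}\quad q\bigl(1+p(2\cos2\psi-q)\bigr).\]
Both are positive, since $1<q<3.05-p$ and $2\cos2\psi>1.62$. Squaring gives
\begin{gather*}
q\sin^2\phi+p\sin^2\psi\ge\sin^2(\phi+\psi),\\
q\sin^2(\phi-\psi)+p\sin^22\psi\ge2\sin(\phi+\psi)\sin(\phi-\psi).
\end{gather*}
Divide by $\sin^2\phi\cos^2\psi$. \eop

\begin{lemma}
We have $k<1/5$.
\end{lemma}
\pf By \eqref{psi}, $(p+q)\tan^2\psi\le e_1/\cos^2\psi\le\frac65e_1$. So \eqref{D} and Lemma \ref{mod} give
\begin{equation}\label{D2}
(1+k)^2+p(1-k^2)\le\tfrac{10}3-\sigma .
\end{equation}
Let $k_0=4/(4+5p)>1/5$. At $k=k_0$ the left side is
\[ L(p)=1+p+24(p+2)/(5p+4)^2 .\]
This convex function has its minimum $2.8487\ldots$ near $p=.76$. Its values at $.35$, $.43$, $.52$, $1.25$ then show that $L(p)\ge L_0>10/3-\sigma$ in each column. At $k=4$ the left side of \eqref{D2} is $25-15p\ge10/3$. It is increasing in $k$ if $p\le1$ and concave if $p\ge1$. Hence either $k<k_0$, or $k>4$ and $p>1$.

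In the latter case $e_3\le2p\tan^2\psi/16<.02$. Then $|t_3-1|^2<.24$ and $p_1p_2<25/9$, contrary to \eqref{I3}. So $k<k_0$.

For fixed $p,q,\psi$, the difference of the sides of \eqref{C} is convex in $k$. It therefore suffices to show that it is negative at $k=1/5$ and at $k=k_0$. By \eqref{psi} this follows from
\[ q+\frac{25p}{24q}<3,\qquad q+\Bigl(p+\frac85\Bigr)\Bigl(\frac{25}{36q}-\frac16\Bigr)-\frac{16}{25p}<2 .\]
Both left sides are increasing in $p$ and convex in $q$. In each column we need only take the largest $p$, with $q=1+\sigma$ and $q=\bar q$. The resulting values are below $2.96$ and $1.994$, respectively. \eop

\noindent{\bf Proof of Theorem \ref{lox}.} Put $\epsilon=q-2$ and
\[ T=\tan^2\phi=\frac{e_3}{2p-e_3}\le\frac1{6p-1}<4,\qquad p'=p(1+T)\le\frac{6p^2}{6p-1}<1.64 .\]
Since $\sin^2\psi\le k^2T$, \eqref{C} implies
\[ \epsilon(1-k)^2\ge4k\bigl(1-(1+p')k\bigr)>0 .\]
Thus $q>2$, so $p<.844$ by Lemma \ref{mod}, and $p'<1.06$. With $k<1/5$ the same inequality now yields
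\begin{equation}\label{k}
k\le.273\,\epsilon,\qquad 4e_1\le8qk^2T\le.6\,q\epsilon^2T .
\end{equation}

We show next that $\epsilon>.3$. By \eqref{I2},
\begin{equation}\label{eps}
\kappa\le pq(\epsilon^2+4e_1)\le pq\epsilon^2(1+.6\,qT).
\end{equation}
Suppose that $\epsilon\le.3$.
\begin{itemize}
\item If $p<.25$, then \eqref{eps} gives $4e_1>.254$. So $e_3<.27$ and $T<1.67$, and \eqref{k} gives $4e_1<.21$.
\item If $.25\le p\le.6$, the right side of \eqref{eps} is at most $.207p\,(1+1.38/(6p-1))$. This is convex in $p$ and below $.195$ at both ends.
\item If $.6<p<.844$, then $\epsilon<.244$ by Lemma \ref{mod} and $T<.385$. The right side of \eqref{eps} is below $.172$.
\end{itemize}
Each case is contradictory. Hence $\epsilon>.3$. By Lemma \ref{mod}, $p<.55$, and $p\le.43$ if $\epsilon\ge.53$.

Apply the second inequality in \eqref{I1} to the entry $w=(t_2-1)^2t_3$ of the admissible triple $(t_1,w,t_2+t_3-w)$. We obtain $|w|(13/3+|w|)\ge2\sqrt\kappa$, so $|t_2-1|^2>.196/p$. Also $e_2<p_2-1\le4/3-\epsilon-p$ by \eqref{e} and Lemma \ref{mod}. Consequently
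\[ 2e_2\ge\frac{.196}p-\Bigl(\frac43-\epsilon-p\Bigr)^2,\qquad
y_2^2\ge\frac{.196}p-\Bigl(\frac43-\epsilon-e_2-p\Bigr)^2 .\]
The function $.196/p-(a-p)^2$ is convex for $p\le.58$. Minimizing it over the permitted $p$, first in one inequality and then in the other, gives the first two columns of bounds below. The third comes from \eqref{k}, or in the last row from $k<1/5$ and $q\le2.831$.
\[
\begin{array}{c|ccc|cc}
&e_2\ge&|y_2|\ge&2qk\le&e_3\ge&e_1+e_2\ge\\ \hline
.3\le\epsilon\le.37&.044&.37&.479&.24&.10\\
.37\le\epsilon\le.53&.085&.49&.733&.19&.16\\
.53\le\epsilon&.158&.63&1.133&.14&.24
\end{array}
\]
To get the last two columns, note that $y_2\ge-y_3/2>-.28$, so $y_2>0$. Moreover
\[ y_2+y_3=q\sin2\psi\le2qk\tan\phi .\]
In each row this gives $\tan\phi>1/2$. As $\tan\phi<2$, we have $y_3=p\sin2\phi>.172$. Therefore
\[ \tan\phi\ge\frac{y_2+.172}{2qk},\qquad e_3\ge.432\sin^2\phi ,\]
and by the Cauchy--Schwarz inequality
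\[ e_1+e_2\ge\frac{y_1^2}{2p_1}+\frac{y_2^2}{2p_2}\ge\frac{(2y_2+.172)^2}{8.24}. \]
These yield the remaining entries. In every row $e_1+e_2+e_3>1/3$, contrary to \eqref{e}. \eop

\section{Case where some generator is not of order 2}

By \eqref{tau}, elements whose squared traces are $\omega_0$, $\omega_1$, $3-\omega_1$ have translation lengths
\begin{equation}\label{len}
.307\ldots,\qquad .215\ldots,\qquad .360\ldots .
\end{equation}

\begin{lemma}\label{short}
Let $\langle f,g\rangle$ be discrete, with $f$ loxodromic. If $f$ and $g$ both move a point $x$ at most $\frac12\log\frac32$, then $g$ preserves $\ax(f)$.
\end{lemma}
\pf Otherwise $t=t(f,g)$ is admissible, by (B) and \eqref{conj}. By Lemma \ref{sum}, $4<\|t\|\le13/3$, so $t$ is exceptional. Then $\tau(f)>.215$ by \eqref{len}, which is impossible. \eop

Two half-turns generate an elementary group. Hence Lemma \ref{short} and Theorem \ref{GM} prove Theorem \ref{twogen}.

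For the rest of the paper let $G$ be discrete, let $x\in\HH$, and suppose that
\[ S=\{g\in G: g\ne id,\ h(x,g(x))\le c\} \]
generates a nonelementary group.

\begin{theorem}\label{inv}
Every element of $S$ has order $2$.
\end{theorem}
\pf By Lemma \ref{short}, $S$ contains no loxodromic. Next, no parabolic $f\in G$ moves $x$ at most $4c$. Otherwise Lemma \ref{sum} gives $4+2|\gamma(f,g)|\le4\cosh5c<6$ for all $g\in S$, and $S$ fixes $\fix(f)$ by (B). So $S$ consists of elliptics.

Suppose that $f\in S$ has order $n\ge3$. For $g\in S$ the group $\langle f,g\rangle$ is elementary by Theorem \ref{GM}. The commutator of $f$ and $g$ is not parabolic, so this group is finite. Some $g\in S$ does not preserve $\ax(f)$. For any such $g$ the group $\langle f,g\rangle$ is $A_4$, $S_4$ or $A_5$. Let $P$ be its fixed point and choose $g'\in S$ with $g'(P)\ne P$.

An element of $S$ of order $m$ has its axis within ${\rm arcsinh}\,s_m$ of $x$, where $s_m=s/\sin(\pi/m)$. Let $m$ be the order of $g$, let $R=h(x,P)$, and let $\alpha,\vartheta\in[0,\pi/2]$ be the angles which $\ax(f)$ makes with $\ax(g)$ and with $[P,x]$. Then $\sinh R\sin\vartheta\le s_n$ and $\sinh R\sin(\alpha-\vartheta)\le s_m$. Hence
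\[ U=\sinh R\cos\vartheta\le\frac{s_m+s_n\cos\alpha}{\sin\alpha},\qquad \sinh^2R\le U^2+s_n^2 .\]
The least angles between the axes of the regular solids, rounded down, give the following bounds.
\[
\begin{array}{cc|ccc|cc}
&n&m=2&m=3&m=4\mbox{ or }5&U\le&\sinh R\le\\ \hline
A_4&3&54.7^\circ&70.5^\circ&&.16&.19\\
S_4&3&35.2^\circ&70.5^\circ&54.7^\circ&.264&.29\\
S_4&4&45^\circ&54.7^\circ&90^\circ&.264&.29\\
A_5&3&20.9^\circ&41.8^\circ&37.3^\circ&.455&.464\\
A_5&5&31.7^\circ&37.3^\circ&63.4^\circ&.3634&.387
\end{array}
\]

We use the following remark. If each of two distinct points lies on three noncoplanar axes of order $\nu\ge3$, then some axis of the first triple is skew to some axis of the second. By (C) these two axes are at least $b(\nu)$ apart.

For $S_4$ we have $h(P,g'(P))\le2R+c<.74<b(4)$. For $A_5$ with $n=5$ we have $R<.378$ and $h(P,g'(P))<.912<b(5)$. For $A_5$ with $n=3$, three noncoplanar axes of order $5$ meet $\ax(f)$ at $P$ at angles less than $37.4^\circ$. They pass within $s_3+.464\sin37.4^\circ<.373$ of $x$, so each is within $.746+c<b(5)$ of the images of all three under $g'$. All these cases contradict the remark.

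Thus $n=3$ and $\langle f,g\rangle=A_4$. Likewise $\langle f,g'\rangle$ is $A_4$ or dihedral, with fixed point $P'\ne P$ on $\ax(f)$. The projection of $x$ to $\ax(f)$ is within $U\le.16$ of $P$. If $\langle f,g'\rangle=A_4$, then $h(P,P')\le.32<b(3)$, again contradicting the remark. So $g'$ is a half-turn $r_z$ with axis perpendicular to $\ax(f)$ at $P'$, and
\[ 0<\rho=h(P,P')\le.16+s=.238 .\]

Normalize so that $P=o$, $r_1,r_2\in\langle f,g\rangle$, and $\ax(f)$ has direction $(1,1,1)$. Then $z_1+z_2+z_3=0$, so $z_j=\sqrt{2/3}\cos(\theta+2\pi j/3)$ with $|\im\theta|=\rho$. The numbers
\[ w_j=4z_j^2=\tfrac43\bigl(1+\cos(2\theta+4\pi j/3)\bigr) \]
have sum $4$, are not all real, and satisfy $|w_j|+|\frac83-w_j|=\frac83\cosh2\rho<3$. Let $f_1,f_2,f_3\in\langle f,g\rangle$ be rotations of order $3$ about $(-1,1,1)$, $(1,-1,1)$, $(1,1,-1)$. Then $\tr^2(f_jr_z)=w_j$, so $t(f_j,r_z)=(1,3-w_j,w_j)$. This triple has norm less than $13/3$, so it is exceptional whenever $w_j$ is not real.

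No three of the numbers $\pm\im\omega_0,\pm\im\omega_1$, with repetition allowed, have sum $0$. Hence exactly one $w_j$ is real. The other two then have real part $\frac43\pm\frac23\cosh2\rho$, which lies in $[.58,.67]\cup[2,2.08]$. No entry of an exceptional triple has such a real part. \eop

\section{Case where all generators are of order 2}

We now prove Theorem \ref{main}. First, some three elements $a_1,a_2,a_3$ of $S$ generate a nonelementary group. If some product $a_1a_2$ has infinite order, take any $a_3\in S$ which does not preserve $\fix(a_1a_2)$. Otherwise the axes of the elements of $S$ meet in pairs but have no common point. Three of them then form a triangle, and the corresponding half-turns have no common fixed point and no invariant line.

Write $a_j=r_{v_j}$, and put
\[ \xi_1=2v_2\cdot v_3,\quad\xi_2=2v_3\cdot v_1,\quad\xi_3=2v_1\cdot v_2,\quad\lambda_j=\xi_j^2,\quad\Delta=4\det(v_1,v_2,v_3)^2 .\]
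Expanding the Gram determinant gives
\begin{equation}\label{gram}
\lambda_1+\lambda_2+\lambda_3+\Delta-4=\xi_1\xi_2\xi_3 .
\end{equation}
We have $\Delta\ne0$, and at most one $\lambda_j$ is $0$. Otherwise the group would preserve a nonzero vector up to sign, and be elementary. The Fricke identity gives $t(a_1a_2,a_3)=(\lambda_3,4-\Delta-\lambda_3,\Delta)$. So by Lemma \ref{three} and Theorem \ref{gap}, for each $j$ either $\lambda_j\in\{0,4-\Delta\}$, or the triple
\begin{equation}\label{trip}
(\lambda_j,\ 4-\Delta-\lambda_j,\ \Delta)
\end{equation}
is positive or exceptional. Also $\tau(a_ja_l)\le2c<.312$. By \eqref{len}, a nonreal first entry of an exceptional triple \eqref{trip} therefore lies in $\Omega=\{\omega_0,\bar\omega_0,\omega_1,\bar\omega_1\}$.

\begin{lemma}\label{list}
For some $C\in\Omega$ we have $\Delta=3-C$, and up to order $(\lambda_1,\lambda_2,\lambda_3)$ is $(0,1,C)$ or $(1,C,C)$.
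\end{lemma}
\pf If every $\lambda_j$ is $0$ or $4-\Delta$, then the square of \eqref{gram} forces $\Delta=4$ or $\Delta=0$, and both are impossible. If some triple \eqref{trip} is positive and none is exceptional, then $0<\Delta<4$ and $0\le\lambda_j<4$ for all $j$. The Gram matrix is then real and positive definite, so the three axes have a common point, which is also impossible. Hence some triple \eqref{trip} is exceptional.

Suppose that $\Delta\ne1$. Then $C=3-\Delta$ has degree $4$ over ${\bf Q}$, and each $\lambda_j$ is one of $0,1,C,C+1$. The equation
\[ (\lambda_1+\lambda_2+\lambda_3-C-1)^2=\lambda_1\lambda_2\lambda_3 \]
has degree at most $3$ in $C$, so it is a polynomial identity. If one $\lambda_j$ is $0$, the others are $1$ and $C$. If none is, the right side is a square only for $(1,1,1)$, $(1,C,C)$ and $(1,C+1,C+1)$, and only the second satisfies the identity. This is the desired conclusion.

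It remains to exclude $\Delta=1$. In this case every $\lambda_j$ lies in $[0,3]\cup\Omega$, and at least one lies in $\Omega$. If only $\lambda_3$ does, then \eqref{gram} is a real quadratic equation for the nonreal number $\xi_3$. So $\lambda_1+\lambda_2=|\lambda_3|+3$ and $\lambda_1\lambda_2=2(|\lambda_3|+\re\lambda_3)$. For each $\lambda_3\in\Omega$ this gives $(\lambda_1-\lambda_2)^2<0$, which is absurd.

We may thus assume that $\lambda_1,\lambda_2\in\Omega$. Up to order and conjugation there are six pairs, and the square of \eqref{gram} gives the following values, to two decimals.
\[
\begin{array}{c|ll}
(\lambda_1,\lambda_2)&\multicolumn{2}{c}{\lambda_3}\\ \hline
(\omega_0,\bar\omega_0)&0&2.62\\
(\omega_0,\omega_0)&2.46-.49i&-.58-.12i\\
(\omega_0,\omega_1)&1.73-1.00i&-.37+1.28i\\
(\omega_0,\bar\omega_1)&.98+1.28i&.87-.60i\\
(\omega_1,\omega_1)&1.97-1.95i&.49+2.58i\\
(\omega_1,\bar\omega_1)&1.39+2.17i&1.39-2.17i
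\end{array}
\]
Only the first row has $\lambda_3\in[0,3]\cup\Omega$. Choose signs so that $\xi_1=\bar\xi_2=1.2486\ldots+.2429\ldots i$. Then $\xi_3\ge0$ by \eqref{gram}.

Normalize so that $x=o$. Then $|\im v_j|\le s$, $|\re v_j|^2\le1+s^2$ and $\im v_j\perp\re v_j$. For $j=1,2$ we have $\re v_j\cdot\re v_3\ge.624-s^2$, so the component of $\re v_3$ perpendicular to $\re v_j$ has length less than $.8$. The vector $w=v_2-v_1$ satisfies $|\re w|^2\le2-\xi_3+4s^2<1.43^2$. Hence
\[ .2429<\im(w\cdot v_3)=\re w\cdot\im v_3+\im w\cdot\re v_3\le(1.43+1.6)s<.24 ,\]
a contradiction. \eop

\noindent{\bf Proof of Theorem \ref{main}.} Write $C=3\cos^2\theta$ with $\theta=\varphi+i\delta$. After a reflection of $\HH$ if necessary, we may assume that $\delta>0$ and $0<\varphi<\pi/2$. Then
\[ 3\cosh2\delta=|C|+|3-C|,\qquad 3\cos2\varphi=|C|-|3-C| .\]
For $C=\omega_0,\bar\omega_0$ this gives $\varphi=45^\circ$ and $\sinh^2\delta=(\sqrt5-2)/6$. For $C=\omega_1,\bar\omega_1$ it gives $\varphi=19.0\ldots^\circ$ and $\sinh^2\delta=.045117\ldots$. Let
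\[ z^\pm=\bigl(\pm\tfrac12,\ \tfrac{\sqrt3}2\cos\theta,\ \tfrac{\sqrt3}2\sin\theta\bigr).\]
The numbers $\lambda_j$ and $\Delta\ne0$ determine the Gram matrix up to the signs of the $v_j$, and hence the half-turns up to conjugacy. By Lemma \ref{list} we may take them to be $r_1,r_2,r_{z^-}$ or $r_2,r_{z^+},r_{z^-}$.

We use the hyperboloid model $X_0^2=1+X_1^2+X_2^2+X_3^2$, with $\ax(r_j)$ as the $X_j$-axis. The axis of $r_{z^\pm}$ is obtained from the line through $o$ with direction $(\pm1,\sqrt3,0)$ by a screw motion along the $X_1$-axis, of length $\delta$ and angle $\varphi$. Put
\begin{gather*}
Y=X_0\sinh\delta-X_1\cosh\delta,\\
Z=X_2\cos\varphi+X_3\sin\varphi,\qquad W=X_3\cos\varphi-X_2\sin\varphi .
\end{gather*}
Then $\sinh^2$ of the distance to the axes of $r_1$, $r_2$, $r_{z^\pm}$ is given by
\[ D_1=X_2^2+X_3^2,\qquad D_2=X_1^2+X_3^2,\qquad D_\pm=\tfrac14(\sqrt3\,Y\pm Z)^2+W^2 .\]
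If $D_2,D_+,D_-\le s^2$, then $|X_1|\le s$ and $|Y|\le2s/\sqrt3$. So $\sinh\delta\le s(\cosh\delta+2/\sqrt3)<.18$, which is false. The half-turns are therefore $r_1,r_2,r_{z^-}$, and they generate $G(1,C,3-C)$.

We now minimize $\max\{D_1,D_2,D_-\}$ over $\HH$. Consider the quadratic form in $(\cos\vartheta,\sin\vartheta)$ given by
\[ \frac{\bigl(\cosh\delta\cos\vartheta+\sqrt3\cos(\vartheta-\varphi)\bigr)^2}{\sinh^2\delta}-\cos^2\vartheta .\]
Let $1/u$ be its maximum, attained at $\vartheta_0\in(0,\pi/2)$. From its trace and determinant,
\begin{equation}\label{quad}
3u^2\sin^2\varphi+\bigl(4+2\sqrt3\cosh\delta\cos\varphi\bigr)u=\sinh^2\delta .
\end{equation}
For $\omega_0$ we find $u=.006047\ldots$ and $\vartheta_0=28.7\ldots^\circ$. For $\omega_1$ we find $u=.006138\ldots$ and $\vartheta_0=12.0\ldots^\circ$.

Let $s_0^2=u/(1-u)$ and consider the curve $(X_1,X_2,X_3)=s_0(\cos\vartheta,\cos\vartheta,\sin\vartheta)$ near $\vartheta_0$. On it $D_1=D_2=Z^2+W^2=s_0^2$ and $X_0^2=s_0^2(1/u+\cos^2\vartheta)$. By the definition of $u$ we have $Y\ge\sqrt3Z>0$ there, and so $D_-\ge s_0^2$, with equality at the point $x_0$ where $\vartheta=\vartheta_0$. It follows that
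\[ dD_-+\mu_1\,dD_1+\mu_2\,dD_2=0\quad\mbox{at }x_0 \]
for some real $\mu_1,\mu_2$. In the coordinates $X_1,X_2,X_3$ we have at $x_0$
\begin{align*}
\partial D_-/\partial X_1&=\sqrt3\,Z\,\bigl(X_1\sinh\delta/X_0-\cosh\delta\bigr)<0,\\
\partial D_-/\partial X_2&=Z\,\bigl(\sqrt3X_2\sinh\delta/X_0-\cos\varphi+2\sin\varphi\tan(\varphi-\vartheta_0)\bigr)<0,
\end{align*}
since $s_0<.08$, $\varphi\le45^\circ$ and $0<\varphi-\vartheta_0<17^\circ$. Hence $\mu_1,\mu_2>0$. The function $D_-+\mu_1D_1+\mu_2D_2$ is then convex on $\HH$, so its critical point $x_0$ is a minimum. Consequently
\[ \min_{\HH}\max\{D_1,D_2,D_-\}=s_0^2 .\]
In other words, the least possible maximal displacement under the three half-turns is $2\,{\rm arcsinh}\,s_0=2\,{\rm arctanh}\sqrt u$.

For $C=\omega_1,\bar\omega_1$ this number is $.1570\ldots>c$, so that case does not occur. For $C=\omega_0,\bar\omega_0$, equation \eqref{quad} is \eqref{u} and the number is $c$. Thus whenever three half-turns in $S$ generate a nonelementary group, one of them moves $x$ exactly $c$. The selection at the start of this section applies to any subset of $S$ which generates a nonelementary group. So the elements which move $x$ less than $c$ generate an elementary group, and $c_K\ge c$.

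Moreover $G$ contains a conjugate of $G(1,\omega_0,\bar\omega_0)$, whose subgroup $\langle r_1r_z,r_2\rangle$ has the parameters of $\Gamma_0$. Since $\Gamma_0$ has least covolume, $G$ is conjugate to $\Gamma_0$.

Finally, $(1,\omega_0,\bar\omega_0)$ is admissible because $\Gamma_0$ is discrete. So $G(1,\omega_0,\bar\omega_0)$ is discrete by Lemma \ref{sym}. It is nonelementary, and it is generated by three half-turns which move $x_0$ exactly $c$. Hence $c_K\le c$. \eop

\end{document}
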